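\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\rP}{\mathrm P}
\newcommand{\rS}{\mathrm S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Quantum ergodicity and equipartition of energy\\ in linear elasticity}
\author{Claude}
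\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a homogeneous isotropic elastic body with clamped or free boundary. Weaver's equipartition law predicts that at high frequency shear and pressure waves share the energy in the ratio $(d-1)(c_\rP/c_\rS)^d$. We prove this law, together with equidistribution in phase space, for a density one sequence of individual eigenfunctions. The result holds for every Bunimovich stadium and every two- or three-dimensional flat torus with spherical holes, whatever the Lam\'e parameters, and for generic Sinai tables. Projections commuting with the operator split waves into two types that interact only at the boundary. The main difficulty is the interference of rays that split and later meet again. We control it by a renewal identity and by continuing the reflection law to complex rays.

\medskip
\noindent{\bf 2020 MSC classes:} primary 58J51; secondary 35P20, 35Q74, 37C83, 74J20.
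\end{abstract}

\tableofcontents

\section{Statement of the problem}\label{sec:problem}

Let $d\in\{2,3\}$ and let $\Omega$ be a connected relatively compact Lipschitz domain in $\R^d$ or in a flat $d$-torus. We assume that $\partial\Omega$ is nonempty and is smooth outside a closed set of zero surface measure. Fix $\lambda,\mu\in\R$ with $\mu>0$ and $d\lambda+2\mu>0$. The Lam\'e operator
\[
\cL=-\mu\Delta-(\lambda+\mu)\nabla\dv
\]
is the self-adjoint operator in $L^2(\Omega;\CC^d)$ defined by the form
\[
\mathcal E[u]=\int_\Omega\Bigl(\lambda|\dv u|^2+\frac\mu2\,|\nabla u+\nabla u^T|^2\Bigr)dx
\]
on $H^1_0$ (clamped boundary) or on $H^1$ (free boundary). Everything below applies to both cases. Let $u_k$ be orthonormal eigenfunctions forming a basis, with eigenvalues $\omega_k^2$ in increasing order. Korn's inequality and the min-max principle give
\begin{equation}\label{korn}
\|u_k\|_{H^1}\le C(1+\omega_k),\qquad \#\{k:\omega_k\le\Lambda\}\asymp\Lambda^d\quad\text{as }\Lambda\to\infty.
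\end{equation}

The symbol of $\cL$ equals $\sum_\sigma c_\sigma^2|\xi|^2\Pi_\sigma(\xi)$, where $\sigma$ runs over the \emph{types} $\rP$ (pressure) and $\rS$ (shear), and
\[
c_\rP=\sqrt{\lambda+2\mu},\quad c_\rS=\sqrt\mu,\qquad
\Pi_\rP(\xi)=|\xi|^{-2}\xi\xi^T,\quad \Pi_\rS=I-\Pi_\rP.
\]
We put $n_\sigma=1/c_\sigma$, so that $n_\rP<n_\rS$.

An \emph{observable} is a classical $d\times d$ pseudodifferential operator $Q$ of order zero whose kernel is compactly supported in $\Omega\times\Omega$. Its mean is
\begin{equation}\label{mean}
\overline Q=\frac{1}{n_\rP^d+(d-1)n_\rS^d}\ \frac1{|\Omega|\,|\mathbb S^{d-1}|}
\int_{\Omega\times\mathbb S^{d-1}}\sum_\sigma n_\sigma^d\,\tr\bigl(\Pi_\sigma Q_{\rm prin}\bigr).
\end{equation}

\begin{definition}
The operator $\cL$ is \emph{quantum ergodic} if every orthonormal basis of eigenfunctions has a subsequence of density one along which $\langle Qu_k,u_k\rangle\to\overline Q$ for all observables $Q$.
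\end{definition}

This asks for more than equidistribution in position and direction. Almost every eigenfunction must contain both types of wave, in a prescribed proportion. Weaver \cite{We} derived this proportion for diffuse fields by counting modes, and it is a basic hypothesis in the study of elastic wave chaos \cite{TS}. For random media it emerges from transport equations \cite{RPK}.

Without a boundary there is a structural obstruction. Capoferri and Vassiliev \cite{CV1,CV2} showed that a self-adjoint elliptic system on a closed manifold, whose principal symbol has simple eigenvalues, commutes modulo smoothing operators with a family of pseudodifferential projections. These split the propagator into separate waves and the spectrum into separate series. Accordingly, quantum ergodicity theorems for systems without boundary are formulated within one invariant subspace at a time \cite{BG,JS}. For our operator the projections are the Fourier multipliers $\Pi_\sigma(D)$. They commute with the differential expression but do not respect the boundary conditions, so any mixing of the two series has to come from the boundary.

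For the scalar Laplacian, quantum ergodicity follows from ergodicity of the geodesic flow \cite{Sh,Ze,CdV} or of the billiard flow \cite{GL,ZZ}. In elasticity a ray may split at each reflection, and the classical system is a branching billiard \cite{SV}. The propagation of defect measures for the Lam\'e system was described by Burq and Lebeau \cite{BL}. The work closest to ours is that of Jakobson, Safarov and Strohmaier \cite{JSS} on scalar Laplacians with discontinuous metrics. They prove quantum ergodicity under an ergodicity hypothesis on transfer operators which incorporate interference, and Colin de Verdi\`ere constructs a class of examples in the appendix to their paper. When split rays almost never meet again, these operators reduce to a Markov process.

\begin{remark}\label{rem:stadium}
Such a reduction is not available for the elastic stadium. Between the parallel sides, a pressure chord followed by a shear chord leads to the same point, at the same time, as the two chords taken in the opposite order. The same happens along each semicircle. Thus interference occurs on open subsets of phase space.
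\end{remark}

To our knowledge, quantum ergodicity has not been established for any elastic body. We therefore address two questions.

\medskip
\noindent\textbf{Question 1\ } Can reflection at the boundary force equipartition in almost all individual eigenfunctions?

\medskip
\noindent\textbf{Question 2\ } Does it do so for the standard chaotic shapes, and for all values of the Lam\'e parameters?

\medskip
We answer both in the affirmative, the second for stadia and for tori with spherical holes.

\section{Main results}\label{sec:main}

A \emph{stadium} is, up to similarity, the convex hull of two open unit discs with distinct centres on the $x_1$-axis.

\begin{theorem}\label{thm:stadium}
In every stadium the operator $\cL$ is quantum ergodic.
\end{theorem}

We call $\Omega$ \emph{piecewise spherical} if, up to a closed null set, $\partial\Omega$ is a finite union of \emph{faces} with the following properties. Each face is an open subset of a sphere (a circle if $d=2$), and different faces have different centres. Each face is either \emph{dispersing}, meaning that $\Omega$ lies locally outside the sphere, or \emph{focusing}, in which case we require it to lie in an open hemisphere. On a torus we apply this definition on the universal cover, with finitely many faces modulo the lattice.

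By the \emph{billiard} in $\Omega$ we always mean the ordinary, non-branching one.

\begin{theorem}\label{thm:spheres}
Let $\Omega$ be piecewise spherical with ergodic billiard. If $d=3$, assume also that some segment in $\Omega$ meets dispersing faces at right angles at both its ends. Then $\cL$ is quantum ergodic.

In particular, $\cL$ is quantum ergodic on a flat torus of dimension two or three from which finitely many disjoint closed balls (at least one) have been removed.
\end{theorem}

A \emph{Sinai table} is a flat $2$-torus with finitely many disjoint closed smooth convex obstacles of positive curvature removed. The tables near a given one $\Omega_0$ are parametrised by the normal displacement $\phi\in C^\infty(\partial\Omega_0)$ of the boundary.

\begin{theorem}\label{thm:generic}
Fix $\lambda$, $\mu$ and a Sinai table $\Omega_0$. For a residual set of small $\phi$, the operator $\cL$ on $\Omega_\phi$ is quantum ergodic.
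\end{theorem}

\begin{corollary}[Equipartition]\label{cor:equi}
Put $\theta_\rP=n_\rP^d/(n_\rP^d+(d-1)n_\rS^d)$ and $\theta_\rS=1-\theta_\rP$. In each of the above cases there is a subsequence of density one along which, for all $\chi\in C(\overline\Omega)$,
\[
\frac{c_\rP^2}{\omega_k^2}\int_\Omega\chi|\dv u_k|^2\to\frac{\theta_\rP}{|\Omega|}\int_\Omega\chi,
\qquad
\frac{c_\rS^2}{\omega_k^2}\int_\Omega\chi|\curl u_k|^2\to\frac{\theta_\rS}{|\Omega|}\int_\Omega\chi .
\]
In particular, the ratio of shear energy to pressure energy tends to $(d-1)(c_\rP/c_\rS)^d$.
\end{corollary}

The only dynamical input is that the billiard flow is ergodic for the Liouville measure in stadia \cite{Bu}, in Sinai tables \cite{Si}, and in $3$-tori with disjoint balls removed \cite{SC,BCST}.

The three theorems follow from one criterion. Let $\cP$ be the set of triples $z=(x,\xi,\sigma)$ with $x\in\Omega$ and $\xi\neq0$. We equip it with the measure $dz=dx\,d\xi$, the Hamiltonian $H(z)=c_\sigma|\xi|$ and the polarisation spaces $E_z=\Pi_\sigma(\xi)\CC^d$. A point of $\cP$ moves with velocity $c_\sigma\xi/|\xi|$ until it reaches the boundary. It then continues along any inward ray with the same $H$ and the same tangential momentum $\eta$. A shear ray is always available. A pressure ray is available when $|\eta|<n_\rP H$, and then the reflection is called \emph{subcritical}. A \emph{trajectory} $\gamma$ results from making a choice at each reflection, and a \emph{chord} is the part of a trajectory between two consecutive reflections.

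\begin{definition}\label{def:sep}
Let $G$ be a measurable set of chords, invariant under dilation of $\xi$ and under time reversal. We say that $G$ is \emph{separating} if the following holds for almost every $z\in\cP$.
\begin{enumerate}[(i)]
\item Every infinite trajectory starting at $z$ contains infinitely many chords from $G$.
\item If $\gamma,\gamma'$ start at $z$ and $\gamma(t)=\gamma'(t)\in\cP$, then they coincide at every earlier time at which one of them runs along a chord from $G$.
\item Any two such trajectories spend the same part of the time $t$ in the type $\rP$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:criterion}
Suppose that the billiard in $\Omega$ is ergodic and that a separating set $G$ exists. If $d=3$, suppose also that there is a set of positive measure of shear chords in $G$ with the following properties: the adjacent shear chords belong to $G$, both ends are subcritical, and the two planes of incidence are neither equal nor perpendicular. Then $\cL$ is quantum ergodic.
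\end{theorem}

\begin{remark}
We do not prove that ergodicity of the billiard alone suffices. In particular, ergodic polygons are not covered.
\end{remark}

Section~\ref{sec:packets} describes the propagation of wave packets. Section~\ref{sec:criterion} contains the proofs of Theorem~\ref{thm:criterion} and Corollary~\ref{cor:equi}. In Section~\ref{sec:algebra} we determine which trajectories can meet in a stadium or a piecewise spherical domain, and deduce Theorems~\ref{thm:stadium} and~\ref{thm:spheres}. Theorem~\ref{thm:generic} is proved in Section~\ref{sec:generic}.

\section{Wave propagation: splitting at the boundary}\label{sec:packets}

\subsection{Plane waves and regular trajectories}\label{sec:plane}

We first recall the classical reflection of plane waves in a half-space, see e.g.\ \cite[Chapter~5]{Ac}. Normalise $H=1$, put $q_\sigma=(n_\sigma^2-|\eta|^2)^{1/2}$ with $q_\rP$ positive imaginary for $|\eta|>n_\rP$, and set
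\[
(\alpha,\beta)=
\begin{cases}
\bigl(|\eta|^2,\ q_\rP q_\rS\bigr)&\text{for the clamped boundary},\\
\bigl((q_\rS^2-|\eta|^2)^2,\ 4|\eta|^2q_\rP q_\rS\bigr)&\text{for the free boundary}.
\end{cases}
\]
Let $\mathcal N$ be the finite set consisting of $0,n_\rP,n_\rS$ and the values of $|\eta|\le n_\rS$ at which $\alpha\beta(\alpha-\beta)=0$. The determinant of the reflection problem is a nonzero multiple of $\alpha+\beta$, which does not vanish for $|\eta|\notin\mathcal N$. Hence an incoming wave of type $\sigma$ determines one shear wave and one pressure wave which together with it satisfy the boundary condition. The pressure wave is evanescent if $|\eta|>n_\rP$.

Let $r_{\sigma'\sigma}$ be the map from the incoming amplitude to the outgoing amplitude of type $\sigma'$, multiplied by the square root of the ratio of the outgoing to the incoming normal speed. We need two facts, valid for $|\eta|\notin\mathcal N$.
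\begin{enumerate}[(R1)]
\item The map $r_{\rS\rS}$ respects the splitting into polarisations normal and parallel to the plane of incidence. It is isometric on the former (absent if $d=2$) and multiplies lengths by $|\alpha-\beta|/|\alpha+\beta|$ on the latter. This factor is nonzero, and it is less than $1$ at subcritical reflections.
\item The map $r_{\rS\rP}$ has norm $2\sqrt{\alpha\beta}/(\alpha+\beta)\ne0$.
\end{enumerate}

Chords of each type carry the measure $dm=dx\,d\eta\,dH$, where $(x,\eta)\in T^*\partial\Omega$ refers to either end. The choice of end is immaterial because $dz=dt\,dm$. Therefore passing to the next chord of a prescribed type is, on chords of a given type, injective and $m$-preserving. In particular, any null set of chords can be enlarged to a null set containing all its ancestors and descendants. We discard such sets without further comment.

A reflection is \emph{regular} if it occurs at a smooth point and $|\eta|/H\notin\mathcal N$. If $\gamma:[0,t]\to\cP$ has only regular reflections, making the same choices for nearby initial points defines a germ of diffeomorphism $\Phi_\gamma$ taking $\gamma(0)$ to $\gamma(t)$.

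\begin{lemma}\label{lem:regular}
For almost every $z$ the following holds, in both directions of time.
\begin{enumerate}[(a)]
\item All trajectories from $z$ consist of finite chords joined by regular reflections.
\item In a bounded time interval they undergo finitely many reflections in total.
\item If $\gamma(t)=\gamma'(t)$, then $d\Phi_\gamma(z)=d\Phi_{\gamma'}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Lines which meet the singular part of the boundary form a null set, and so do tangent lines, by Sard's theorem. On a torus almost every half-line is dense and thus meets the boundary. The condition $|\eta|/H\in\mathcal N$ defines an $m$-null set.

(b) Otherwise K\"onig's lemma gives a single trajectory with infinitely many reflections in finite time. It converges to a boundary point. Since $\Omega$ is Lipschitz, there is a vector $b$ with $b\cdot\nu\ge1$ for all inward unit normals $\nu$ near that point. Each reflection adds a positive multiple of $\nu$ to $\xi$, and this multiple is at least $H(n_\rS^2-n_\rP^2)^{1/2}$ when the type changes. As $b\cdot\xi$ is bounded, the type changes finitely often. So the trajectory ends with an infinite billiard orbit of finite length. By Poincar\'e recurrence such orbits form a null set.

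(c) The equality $\gamma(t)=\gamma'(t)$ persists for nearby $t$, so we may take $t$ rational. Two smooth maps have the same differential almost everywhere on the set where they agree, and there are countably many pairs of maps to consider.
\end{proof}

\subsection{Wave packets}

Let $h\to0$. For $z=(x_0,\xi,\sigma)$ and a \emph{profile} $F\in L^2(\R^d)\otimes E_z$ put
\[
\varphi_z[F](x)=h^{-d/4}e^{i\xi\cdot(x-x_0)/h}F\bigl(h^{-1/2}(x-x_0)\bigr),
\]
cut off to a small neighbourhood of $x_0$. The map $F\mapsto\varphi_z[F]$ is asymptotically isometric, and packets at different points of $\cP$ are asymptotically orthogonal. Put $U(t)=e^{-it\sqrt\cL}$. The next proposition is a version of the Gaussian beam construction \cite{Ra}.

\begin{proposition}\label{prop:packets}
Let $z$ be as in Lemma~\ref{lem:regular} and let $t>0$ not be a reflection time. Then
\begin{equation}\label{evolution}
U(t)\varphi_z[F]=\sum_\gamma\varphi_{\gamma(t)}[M_\gamma F]+o_{L^2}(1),\qquad M_\gamma=V_\gamma\otimes r_\gamma,
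\end{equation}
where the sum runs over trajectories of duration $t$ starting at $z$. Here $r_\gamma$ is the product of the maps $r_{\sigma'\sigma}$ along $\gamma$. The operator $V_\gamma$ is unitary, independent of $h$, and determined by $d\Phi_\gamma(z)$ up to a scalar. The $M_\gamma$ are multiplicative under concatenation. The analogous formula holds for $U(-t)$, with trajectories ending at $z$ and operators $M_\gamma^*$.
\end{proposition}

\begin{proof}
By density and iteration, it suffices to treat Schwartz profiles and short intervals $[t_1,t_2]$ containing at most one reflection. We construct a smooth $u(t,x)$ satisfying the boundary condition, with
\begin{equation}\label{residual}
\|h^2(\partial_t^2+\cL)u\|_{L^1_tL^2_x}=o(h),
\end{equation}
which at $t_1$ and $t_2$ equals the required sums of packets up to $o(1)$. At these two times it will also satisfy $(ih\partial_t-H)u=o(1)$ and $(h^2\cL-H^2)u=o(1)$. Then $v=(ih\partial_t+h\sqrt\cL)u$ equals $2Hu+o(1)$ at both times. Since $(ih\partial_t-h\sqrt\cL)v=-h^2(\partial_t^2+\cL)u$, Duhamel's formula gives $v(t_2)=U(t_2-t_1)v(t_1)+o(1)$, which is \eqref{evolution}.

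\emph{Free flight.} Let $\psi$ be a cut-off equal to $1$ near $\xi$ and supported away from $0$. Then
\begin{equation}\label{free}
w(t)=e^{-itc_\sigma|D|}\,\Pi_\sigma(D)\psi(hD)\varphi_z[F]
\end{equation}
solves $(\partial_t^2+\cL)w=0$ in $\R^d$. Taylor expansion of the multiplier at $\xi$ gives $w(t)=\varphi_{z(t)}[F_t+O(h^{1/2})]$, with remainder in the Schwartz topology, where $z(t)$ is the free motion and $F_t=e^{-itH''(\xi)D\cdot D/2}F$. No $h$-dependent phase appears, because $\xi\cdot\partial_\xi H=H$. If there is no reflection, we take for $u$ a cut-off of $w$.

\emph{Reflection.} Let the reflection occur at $t=0$, $x=0$, and write $\Omega$ locally as $\{\varrho>0\}$, where $\varrho=x_d-\frac12Kx'\cdot x'+O(|x'|^3)$. Let the index $j$ run over the incoming ray ($j=0$) and the one or two outgoing rays. They have types $\sigma_j$, momenta $\xi^j=(\eta,\xi^j_d)$ and velocities $v^j$. Let $w_j$ be the solution \eqref{free} which at $t=0$ is centred at $(0,\xi^j)$ and has profile $F_j$. Put $\tau=h^{-1/2}t$ and $y'=h^{-1/2}x'$, and define unitary operators
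\[
(T_jF)(\tau,y')=|v^j_d|^{1/2}\,e^{i\xi^j_dKy'\cdot y'/2}\,F\bigl((y',0)-\tau v^j\bigr).
\]
On the boundary near the origin,
\[
w_j=h^{-d/4}e^{i(\eta\cdot x'-Ht)/h}\Bigl(|v_d^j|^{-1/2}(T_jF_j)(\tau,y')+O(h^{1/2})\Bigr),
\]
and the same holds for $h\nabla w_j$ with an additional factor $i\xi^j$. By transversality the remainders decay rapidly in $(\tau,y')$, with all derivatives. We choose
\[
F_j=(T_j^{-1}T_0\otimes r_{\sigma_j\sigma_0})F_0\qquad\text{for }j\ne0.
\]

Call a \emph{layer} any function $h^{-d/4}e^{i(\eta\cdot x'-Ht)/h}B(\tau,y',\varrho/h)$ with $B$ bounded in the Schwartz class of the half-space. A layer has norm $O(h^{3/4})$ in $L^1_tL^2_x$, and $h^2(\partial_t^2+\cL)$ maps layers to layers. If the reflection is not subcritical, we add to $\sum_jw_j$ the layer given by the evanescent wave associated with the incoming amplitude $|v^0_d|^{-1/2}T_0F_0$. The operator $h^2(\partial_t^2+\cL)$ maps this layer to $h^{1/2}$ times a layer, because the plane evanescent wave solves the equation and $\nabla\varrho=e_d+O(h^{1/2}|y'|)$.

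Cut the sum off near $x=0$. By the choice of the $F_j$ it satisfies the boundary condition up to a relative error $O(h^{1/2})$, the traction being multiplied by $h$. We remove this error exactly by adding $h^{1/2}$ times a layer. For the clamped boundary we use the normal profile $e^{-\varrho/h}$. For the free boundary we use $(\varrho/h)e^{-\varrho/h}$ and the invertibility of $\mu I+(\lambda+\mu)\nu\nu^T$. The resulting $u$ satisfies \eqref{residual} with the bound $O(h^{5/4})$. At $t_1<0$ only the incoming packet is non-negligible in $\Omega$, and at $t_2>0$ only the outgoing ones are.

\emph{The operators $V_\gamma$.} They are products of the operators $e^{-itH''D\cdot D/2}$ and $T_j^{-1}T_0$. Each factor conjugates phase space translations by a linear symplectic map. For the first this map is the linearised free flow. For $T_j$ it is
\[
\bigl((y',0)-\tau v^j,\ \zeta\bigr)\longmapsto\bigl(\tau,\ y';\ -v^j\cdot\zeta,\ \zeta'+\xi_d^jKy'\bigr).
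\]
This is the linearisation of the map that assigns to a phase point the time and place at which its ray crosses the boundary, together with $-H$ and the tangential momentum. Hence $V_\gamma$ corresponds to $d\Phi_\gamma$. By Schur's lemma this determines $V_\gamma$ up to a scalar.

The formula for $U(-t)$ follows by complex conjugation. Pairing it with \eqref{evolution} over a single short interval identifies its profile operators as the adjoints.
\end{proof}

Let $M^t(z',z)$ be the sum of the $M_\gamma$ over trajectories going from $z$ to $z'$ in time $t$. By Lemma~\ref{lem:regular}(c) it has the form $V\otimes R^t(z',z)$ with $V$ unitary. The map $R^t(z',z):E_z\to E_{z'}$ is defined up to a unimodular factor. For a bounded field $a(z)\in\operatorname{End}E_z$ we put, following the scalar construction of \cite{JSS},
\begin{equation}\label{Xi}
(\Xi_ta)(z)=\sum_{z'}R^t(z',z)^*\,a(z')\,R^t(z',z).
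\end{equation}
Unitarity of $U(t)$ gives $\Xi_tI=I$, and hence $\|\Xi_ta\|\le\sup\|a\|$. Because of interference, the $\Xi_t$ need not form a semigroup.

\section{Spectral analysis: mixing the two series}\label{sec:criterion}

\subsection{Preparatory lemmata}

The projections $\Pi_\sigma(D)$ commute with the differential expression $\cL$ on $\R^d$ or on the torus. So for $\chi\in C_c^\infty(\Omega)$ and $h\omega_k\in[1,2]$, estimate \eqref{korn} gives
\begin{equation}\label{shell}
\bigl\|\bigl(c_\sigma^2|hD|^2-h^2\omega_k^2\bigr)\Pi_\sigma(D)\chi u_k\bigr\|=O(h).
\end{equation}

Let $Q$ be a self-adjoint observable. Fix a real $\psi\in C_c^\infty((1/2,3))$ equal to $1$ near $[1,2]$, and put
\begin{equation}\label{defa}
a(z)=\psi(H(z))\,\Pi_\sigma Q_{\rm prin}\Pi_\sigma\big|_{E_z},\qquad
f_T=\frac2T\int_0^T\Bigl(1-\frac tT\Bigr)\Xi_ta\,dt .
\end{equation}

\begin{lemma}\label{lem:variance}
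For every $T>0$,
\[
\limsup_{h\to0}\ (2\pi h)^d\sum_{1\le h\omega_k\le2}|\langle Qu_k,u_k\rangle|^2\le\int_\cP\tr(af_T)\,dz .
\]
\end{lemma}

\begin{proof}
Fix $g\in C_c^\infty(\R^d)$ with $\|g\|=1$. Define $W_z:E_z\to L^2$ by $W_ze=\varphi_z[g\otimes e]$, and let
\[
A=(2\pi h)^{-d}\int_\cP W_z\,a(z)\,W_z^*\,dz .
\]
This is the anti-Wick quantisation of $\sum_\sigma\psi(c_\sigma|\xi|)\Pi_\sigma Q_{\rm prin}\Pi_\sigma$. It is self-adjoint, uniformly bounded, and differs by $o(1)$ in norm from the usual semiclassical quantisation. In particular $A\varphi_z[F]=\varphi_z[a(z)F]+o(1)$.

Take $\chi=1$ near the support of $Q$. By \eqref{shell}, the two functions $\Pi_\sigma(D)\chi u_k$ have semiclassical frequencies concentrated on the disjoint spheres $c_\sigma|\xi|=h\omega_k$. The cross terms in $\langle Qu_k,u_k\rangle$ and in $\langle Au_k,u_k\rangle$ are therefore $o(1)$, while the diagonal terms have the same symbols on these spheres. Thus $\langle Qu_k,u_k\rangle=\langle Au_k,u_k\rangle+o(1)$ uniformly, and by \eqref{korn} we may replace $Q$ with $A$.

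The operator $A_T=T^{-1}\int_0^TU(-t)AU(t)\,dt$ has the same diagonal entries as $A$. Hence
\[
\sum_k|\langle Au_k,u_k\rangle|^2\le\Tr A_T^2=\frac2T\int_0^T\Bigl(1-\frac tT\Bigr)\Tr\bigl(AU(-t)AU(t)\bigr)\,dt .
\]
By the definition of $A$,
\[
(2\pi h)^d\Tr\bigl(AU(-t)AU(t)\bigr)=\int_\cP\tr\bigl(a(z)\,W_z^*U(-t)AU(t)W_z\bigr)\,dz .
\]
Proposition~\ref{prop:packets} shows that $W_z^*U(-t)AU(t)W_z\to(\Xi_ta)(z)$ for almost all $(t,z)$. Dominated convergence completes the proof.
\end{proof}

\begin{lemma}\label{lem:boundary}
For measurable $B\subset\Omega$ and $\Lambda,N\ge1$,
\[
\sum_{\omega_k\le\Lambda}\|u_k\|^2_{L^2(B)}\le C\Lambda^d\bigl(|B|N^d+N^{-2}\bigr).
\]
\end{lemma}

\begin{proof}
Let $J$ be an extension operator from $\Omega$ that is bounded on $L^2$ and on $H^1$. Let $S$ be the Fourier projection onto frequencies at most $N\Lambda$. The squared Hilbert--Schmidt norm of $\mathbf 1_BSJ$ is at most $C|B|(N\Lambda)^d$. By \eqref{korn}, $\|(1-S)Ju_k\|\le C/N$ for each of the $O(\Lambda^d)$ indices $k$.
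\end{proof}

\subsection{A renewal identity}

Assume the hypotheses of Theorem~\ref{thm:criterion}. We restrict attention to chords with $1/2\le H\le3$, so that $m$ is finite, and identify a chord with its midpoint.

A \emph{passage} from a chord $z$ is a trajectory from $z$ to the first subsequent chord belonging to $G$. By Definition~\ref{def:sep}(i) and K\"onig's lemma there are finitely many passages from $z$. Group them into classes $i$ according to their final chord $z_i$ and duration $t_i$. The sum of the $M_\gamma$ over class $i$ has the form $M_i=V_i\otimes R_i$, with $V_i$ unitary and $R_i=R_i(z):E_z\to E_{z_i}$.

\begin{lemma}\label{lem:renewal}
For almost every chord $z$ and almost every $t>\max_it_i$,
\begin{equation}\label{renewal}
(\Xi_ta)(z)=\sum_iR_i^*\,(\Xi_{t-t_i}a)(z_i)\,R_i .
\end{equation}
Moreover, for almost every chord $z$ and almost every $z'\in G$,
\begin{equation}\label{stochastic}
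\sum_iR_i^*R_i=I,\qquad\sum_{(z,i):\ z\in G,\ z_i=z'}R_iR_i^*=I .
\end{equation}
\end{lemma}

\begin{proof}
Multiplicativity gives $M^t(z',z)=\sum_iM^{t-t_i}(z',z_i)M_i$. For a given $z'$ at most one class contributes. Indeed, suppose that $\gamma(t)=\gamma'(t)$, where $\gamma$ and $\gamma'$ begin with passages of classes $i$ and $j$, and $t_i\le t_j$. Definition~\ref{def:sep}(ii) gives $\gamma'(t_i)=z_i\in G$, so $t_j=t_i$ and $z_j=z_i$. There are thus no cross terms in \eqref{Xi}, and \eqref{renewal} follows.

Replacing $a$ with $I$ gives the first identity in \eqref{stochastic}. The second is the same identity for $U(-t)$. Here we use that time reversal preserves $G$, permutes the passages between chords of $G$, and replaces $M_\gamma$ with $M_\gamma^*$.
\end{proof}

\begin{proposition}\label{prop:harmonic}
Let $f(z)\in\operatorname{End}E_z$ be a bounded measurable Hermitian field on chords such that
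\begin{equation}\label{harmonic}
f(z)=\sum_iR_i^*f(z_i)R_i\qquad\text{almost everywhere.}
\end{equation}
Then $f=\kappa(H)I$ almost everywhere, for some scalar function $\kappa$.
\end{proposition}

\begin{proof}
Expand
\[
\int_G\sum_i\|f(z_i)R_i-R_if(z)\|_{\rm HS}^2\,dm(z).
\]
The first identity in \eqref{stochastic} shows that the terms $\|R_if(z)\|_{\rm HS}^2$ contribute $\int_G\tr f^2\,dm$. The terms $\|f(z_i)R_i\|_{\rm HS}^2$ contribute the same amount. To see this, represent each class by its lexicographically first passage, change the variable from $z$ to $z_i$, which preserves $m$, and use the second identity. By \eqref{harmonic} the cross terms contribute $-2\int_G\tr f^2\,dm$. The integral therefore vanishes, and
\begin{equation}\label{intertwine}
f(z_i)R_i=R_if(z)\qquad\text{for almost every }z\in G\text{ and all }i.
\end{equation}

Consider the passage from $z$ that chooses the type $\rS$ at every reflection, and give its class the index $0$. By Definition~\ref{def:sep}(iii) it is the only passage in this class. So $R_0$ is, up to a unimodular factor, a product of reflection coefficients. By (R1) and (R2), $R_0$ is invertible if $z$ is a shear chord and nonzero if $z$ is a pressure chord.

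On shear chords in $G$, the map $z\mapsto z_0$ is a first return map of the billiard, so it is ergodic on each level of $H$. By \eqref{intertwine} it preserves the eigenvalues of $f$. On these chords the eigenvalues therefore depend only on $H$. If $d=2$, this already says that $f=\kappa(H)I$ there.

Let $d=3$, and let $z$ be one of the chords in the additional hypothesis. Formula \eqref{intertwine} and its adjoint show that $f(z)$ commutes with $r_{\rS\rS}^*r_{\rS\rS}$ for the reflection at the end of $z$. Applied to the preceding shear chord, they show that $f(z)$ commutes with $r_{\rS\rS}r_{\rS\rS}^*$ for the reflection at the beginning of $z$. By (R1), the polarisations lying in the two planes of incidence are both eigenvectors of $f(z)$. They are neither parallel nor orthogonal, so the Hermitian $2\times2$ matrix $f(z)$ is scalar. Such chords have positive measure on every level of $H$. Hence again $f=\kappa(H)I$ on almost all shear chords in $G$.

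For a pressure chord $z\in G$, formula \eqref{intertwine} with $R_0\ne0$ now gives $f(z)=\kappa(H)$. Finally, \eqref{harmonic} and \eqref{stochastic} extend the conclusion to all chords.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:criterion} and Corollary~\ref{cor:equi}}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $Q$ be self-adjoint with $\overline Q=0$. A fixed shift in $t$ changes the weight in \eqref{defa} by $O(1/T)$ in $L^1(\R)$. So as $T\to\infty$ the oscillation of $f_T$ along each chord tends to zero, and \eqref{renewal} gives
\[
f_T(z)-\sum_iR_i^*f_T(z_i)R_i\to0
\]
boundedly and almost everywhere. Let $f$ be a weak-$*$ limit point of the $f_T$ in $L^\infty(m)$. The set of chords splits into countably many pieces, on each of which the maps $z\mapsto z_i$ are finitely many measure-preserving injections. We may therefore pass to the limit, and $f$ satisfies \eqref{harmonic}. By Proposition~\ref{prop:harmonic}, $f=\kappa(H)I$. Along the corresponding sequence of $T$,
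\[
\int_\cP\tr(af_T)\,dz\to
\int_0^\infty\psi(H)\kappa(H)H^{d-1}dH\ \int_{\Omega\times\mathbb S^{d-1}}\sum_\sigma n_\sigma^d\tr(\Pi_\sigma Q_{\rm prin})=0 .
\]
Lemma~\ref{lem:variance} and dyadic summation yield
\begin{equation}\label{QE}
\sum_{\omega_k\le\Lambda}\bigl|\langle Qu_k,u_k\rangle-\overline Q\bigr|^2=o(\Lambda^d).
\end{equation}

For a general self-adjoint $Q$, take $\chi\in C_c^\infty(\Omega;[0,1])$ with mean $\overline\chi>0$ and write
\[
\langle Qu_k,u_k\rangle-\overline Q=\bigl\langle(Q-\overline Q\chi/\overline\chi)u_k,u_k\bigr\rangle
+\overline Q\bigl(\langle\chi u_k,u_k\rangle/\overline\chi-1\bigr).
\]
The observable in the first term has mean zero. By Lemma~\ref{lem:boundary}, the mean square of the second term is arbitrarily small when $\{\chi\ne1\}$ has small measure. So \eqref{QE} holds for all self-adjoint observables, and by linearity for all observables. Since $\limsup_k|\langle Qu_k,u_k\rangle|\le\sup\|Q_{\rm prin}\|$, a diagonal argument over a countable dense set of symbols gives a single subsequence of density one.
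\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equi}]
We show that the conclusion follows from quantum ergodicity. Let $\chi\in C_c^\infty(\Omega)$. By \eqref{shell} with $h=1/\omega_k$, the two left-hand sides equal $\langle Qu_k,u_k\rangle+o(1)$, with $Q_{\rm prin}=\chi\Pi_\rP$ and $Q_{\rm prin}=\chi\Pi_\rS$ respectively. Formula \eqref{mean} gives the stated limits.

It remains to exclude concentration of energy at the boundary. Let $\vartheta$ be real with $1-\vartheta\in C_c^\infty(\Omega)$. Testing the eigenvalue equation against $\vartheta^2u_k$ gives $\mathcal E[\vartheta u_k]=\omega_k^2\|\vartheta u_k\|^2+O(\omega_k)$. By Korn's inequality, along our subsequence
\[
\limsup\omega_k^{-2}\|\vartheta\nabla u_k\|^2\le C\lim\|\vartheta u_k\|^2=\frac C{|\Omega|}\int_\Omega\vartheta^2 ,
\]
and the right-hand side can be made arbitrarily small.
\end{proof}

\section{Interference in stadia and piecewise spherical domains}\label{sec:algebra}

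We regard the stadium as having three faces: the two semicircles and the \emph{channel}, which is the union of the two sides $x_2=\pm1$. On a torus we lift trajectories and faces to $\R^d$. A \emph{run} is a maximal sequence of consecutive reflections in one face. We shall prove the following.

\begin{proposition}\label{prop:sep}
In a stadium or a piecewise spherical domain, the set $G$ of chords whose ends lie on different faces is separating.
\end{proposition}

The point is that the commutations of Remark~\ref{rem:stadium} are the only source of interference. Complex rays and isotropic directions have been used in the study of periodic billiard orbits, see Glutsyuk \cite{Gl}. Here they serve to show that the square roots produced by successive runs are independent.

\subsection{Runs as algebraic maps}

Put $p=\xi/H$, so that $p\cdot p=n_\sigma^2$. The dot always denotes the complex bilinear product, and $y\wedge p$ is the linear map $v\mapsto(y\cdot v)p-(p\cdot v)y$. An oriented line of type $\sigma$ through $x$ is described by $p$ and by its angular momentum $L_c=(x-c)\wedge p$ about any one point $c$. We have
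\begin{equation}\label{shift}
L_{c'}=L_c+(c-c')\wedge p .
\end{equation}
Allowing $x$ and $p$ to be complex, we obtain the variety $\mathcal X_\sigma$ of \emph{complex rays}. It is a vector bundle over the quadric $p\cdot p=n_\sigma^2$, so it is smooth and irreducible. Nonempty open sets of real rays are Zariski dense in it.

\emph{A spherical face.} Let the face have centre $c$ and radius $r$. Reflections in it preserve $L=L_c$. On the plane of motion $L^2=-\ell^2$, where $\ell^2=-\frac12\tr L^2$. For each type $\tau$ put
\[
s_\tau=\sqrt{n_\tau^2r^2-\ell^2},\qquad Z_\tau^{\pm1}=\frac{s_\tau\pm L}{n_\tau r}.
\]
For real $s_\tau$, the maps $Z_\tau^{\pm1}$ are mutually inverse rotations of that plane. At a reflection point $c+y$ we have $r^2p=(y\cdot p+L)y$, and likewise for the outgoing momentum $p'$. Moreover $y\cdot p=\epsilon s_\sigma$ and $y\cdot p'=-\epsilon s_{\sigma'}$, where $\epsilon=1$ for a focusing face and $\epsilon=-1$ for a dispersing one. Hence $p'=-(n_{\sigma'}/n_\sigma)Z_{\sigma'}^{-\epsilon}Z_\sigma^{-\epsilon}p$. A run with incoming type $\sigma$ and outgoing type $\sigma'$ therefore acts by
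\begin{equation}\label{sphereletter}
L_c'=L_c,\qquad p'=(-1)^{(k_\rP+k_\rS)/2}\,\frac{n_{\sigma'}}{n_\sigma}\,Z_\rP^{k_\rP}Z_\rS^{k_\rS}\,p .
\end{equation}
Here $-\epsilon k_\tau$ is the number of chord ends of type $\tau$ at the reflection points of the run.

\emph{The channel.} Describe a ray by $p$ and by the abscissa $X$ at which it crosses $\{x_2=0\}$. Put $q_\tau=\sqrt{n_\tau^2-p_1^2}$ and write $p_2=\epsilon q_\sigma$ with $\epsilon=\pm1$. One reflection adds $p_1(1/q_\sigma+1/q_{\sigma'})$ to $X$. So a run acts by
\begin{equation}\label{channelletter}
p_1'=p_1,\qquad p_2'=(-1)^{(k_\rP+k_\rS)/2}\,\epsilon\, q_{\sigma'},\qquad
X'=X+p_1\Bigl(\frac{k_\rP}{q_\rP}+\frac{k_\rS}{q_\rS}\Bigr),
\end{equation}
where $k_\tau$ is the number of chord ends of type $\tau$.

A \emph{letter} is a real analytic germ of the form \eqref{sphereletter} or \eqref{channelletter}, with positive square roots and with integers $k_\tau$ of either sign satisfying
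\begin{equation}\label{parity}
k_\tau\equiv\delta_{\tau\sigma}+\delta_{\tau\sigma'}\pmod 2 .
\end{equation}
Letters belonging to one face compose by addition of the exponents $k_\tau$, and the inverse of a letter is a letter. If $k_\rP=k_\rS=0$, then $\sigma=\sigma'$ and the letter is the identity. Otherwise we call it \emph{nontrivial}, and then $|k|:=|k_\rP|+|k_\rS|\ge2$.

The \emph{roots} of a spherical letter are the $s_\tau$ with $k_\tau\ne0$. A channel letter has at most one root, namely $q_\tau$ with $\tau\neq\sigma$ and $k_\tau\neq0$. We do not count $q_\sigma=\epsilon p_2$, which is rational. By \eqref{parity}, the outgoing ray is a rational function of the incoming ray and the roots. The squares of the roots, called \emph{radicands}, are polynomials on $\mathcal X_\sigma$.

A \emph{reduced word} is a composition $g_N\circ\dots\circ g_1$ of nontrivial letters in which consecutive letters belong to different faces.

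\subsection{Independence of the square roots}

\begin{lemma}\label{lem:escape}
Let $g_N\circ\dots\circ g_1$ be reduced and let $\Delta$ be a radicand of $g_N$. There is a complex ray with the following properties.
\begin{enumerate}[(a)]
\item At this ray $\Delta=0$ and $d\Delta\neq0$, while the other radicand of $g_N$, if any, is nonzero.
\item Starting from this ray one can apply the formulae for $g_{N-1}^{-1},\dots,g_1^{-1}$ in turn, with suitable signs of the roots, so that no radicand or denominator vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a real orthonormal pair $e_1,e_2$ whose span is not orthogonal to the difference of any two distinct centres occurring in the word. For $d=2$ take the standard basis. Say that a sequence of complex rays \emph{escapes with centre} $c\in\CC^d$ if
\[
p=\rho\,(e+o(1)),\qquad L_c=o(|\rho|),\qquad|\rho|\to\infty,
\]
where $e$ is one of the isotropic vectors $e_1\pm ie_2$.

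\emph{Spherical step.} Let the sequence escape with centre $c$, and apply a nontrivial letter with centre $c'$. Suppose that $\delta=c-c'$ satisfies $\delta\cdot e\ne0$. By \eqref{shift}, $L_{c'}=\rho(\delta\wedge e+o(1))$, and so $\ell^2=-\rho^2((\delta\cdot e)^2+o(1))$. The radicands thus tend to infinity, and we may choose $s_\tau=\operatorname{sgn}(k_\tau)\rho\,(\delta\cdot e+o(1))$. Each of the $|k|$ factors in \eqref{sphereletter} is then a nonzero constant times $\rho\,(\delta\cdot e+\delta\wedge e+o(1))$. Since $(\delta\wedge e)e=(\delta\cdot e)e$, we obtain
\[
p'=C\rho^{1+|k|}(e+o(1)),\quad C\neq0,\qquad L'_{c'}=O(|\rho|).
\]
The new sequence escapes with centre $c'$.

\emph{Channel step.} Let the sequence escape with centre $(X_0,0)$, where $X_0$ is real. Then $X\to X_0$ and $q_\tau=\pm ip_1(1+o(1))$. If both $k_\tau$ are nonzero, choose the sign of the root so that the two terms added to $X$ in \eqref{channelletter} have limits on the same imaginary half-axis. In all cases the new sequence escapes with centre $(X_0\pm i|k|,0)$, possibly with $e$ conjugated. This centre satisfies the hypothesis of the spherical step for both semicircles.

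These two steps carry a sequence that escapes with the centre of a spherical face through any reduced word beginning with a different face. It remains to start the sequence on $\{\Delta=0\}$.

Suppose that $g_N$ is spherical, with centre $c$ and $\Delta=n_\tau^2r^2-\ell^2$. Take $L_c=n_\tau r\,e_1\wedge e_2$ and $p=n_\sigma(e_1\cos\theta+e_2\sin\theta)$, with $\theta\to i\infty$. This sequence escapes with centre $c$. It satisfies (a), because $\ell^2$ is nonzero and homogeneous in $L_c$, and because $n_\rP\neq n_\rS$.

Suppose that $g_N$ is a channel letter, with $\Delta=n_\tau^2-p_1^2$ and $\tau\neq\sigma$. Take $p=(n_\tau,(n_\sigma^2-n_\tau^2)^{1/2})$ and $X\to\infty$. Since $p_2\neq0$, the function $p_1$ is a local coordinate, and (a) holds. If $N>1$, the next letter is spherical, with centre $c$, say. Here $L_c=\ell\,e_1\wedge e_2$ with $|\ell|\to\infty$. With suitable signs, each factor in \eqref{sphereletter} is a nonzero constant times $\ell\,(i+e_1\wedge e_2+o(1))$. The matrix $i+e_1\wedge e_2$ is $2i$ times the projection onto one isotropic line along the other, and $p$ is not isotropic. Hence $p'=C\ell^{|k|}(e+o(1))$ with $C\neq0$. As $|k|\ge2$, the new sequence escapes with centre $c$.

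In both cases a sufficiently late member of the sequence is the required ray.
\end{proof}

\begin{lemma}\label{lem:free}
A nonempty reduced word is not the identity germ. If all its letters are spherical, it is not the germ of a translation either.
\end{lemma}

\begin{proof}
Let $\mathbf r_0$ be the variable initial ray and $\mathbf r_j=g_j(\mathbf r_{j-1})$. In the field of meromorphic germs, let $K_0=\CC(\mathbf r_0)$, and let $K_j$ be obtained from $K_{j-1}$ by adjoining the roots of $g_j$. We claim that each root, when adjoined, doubles the degree.

We argue by induction on the length $N$, for all reduced words at once. Only the roots of $g_N$ need to be considered. Letters are local diffeomorphisms, so $\CC(\mathbf r_{N-1})$ is the function field of a variety $\mathcal X_\sigma$. The field $K_{N-1}$ is generated over $\CC(\mathbf r_{N-1})$ by the roots of the reduced word $g_1^{-1}\circ\dots\circ g_{N-1}^{-1}$. By the induction hypothesis, each of these roots doubles the degree.

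Let $\Delta$ be a radicand of $g_N$, and take the ray given by Lemma~\ref{lem:escape}. Part (b) provides successive holomorphic choices of all these roots near that ray. Since each extension has degree two, these choices define an embedding of $K_{N-1}$, over $\CC(\mathbf r_{N-1})$, into the field of meromorphic germs at that ray. By part (a), neither $\Delta$ nor its product with the other radicand is a square in the latter field. So they are not squares in $K_{N-1}$. This holds for each radicand of $g_N$, which proves the claim.

If no letter has a root, the word is a single channel letter with exactly one nonzero exponent, and it changes $X$. Otherwise let $g_j$ be the last letter with a root. By the claim, changing the sign of this root defines an automorphism of $K_j$ over $K_{j-1}$. This automorphism moves $\mathbf r_j$. Indeed, in \eqref{channelletter} it changes $X'$, and in \eqref{sphereletter} it multiplies $p'$ by $\pm Z_\tau^{-2k_\tau}$, a rotation through a nonconstant angle. Hence $\mathbf r_j$ is not a rational function of $\mathbf r_0$. Letters without roots are birational, so $\mathbf r_N$ is not a rational function of $\mathbf r_0$ either. But translations act rationally on rays.
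\end{proof}

\subsection{Proofs of Theorems~\ref{thm:stadium} and~\ref{thm:spheres}}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
For condition (i) we check that runs of regular reflections are finite. A run in a dispersing face consists of one reflection. In the channel $p_1\neq0$ is conserved, so the reflection points advance by steps bounded below. In a focusing face they lie on an open semicircle of a fixed great circle. They advance in a fixed sense by one of two angles in $(0,\pi)$, and cannot jump over the complementary semicircle.

We turn to (ii) and (iii). Let $\gamma,\gamma'$ start at $z$, with $\gamma(t)=\gamma'(t)$. On a torus, lift them so that their endpoints coincide. Their initial rays then differ by a lattice translation $\Theta$. In $\R^d$ put $\Theta=\mathrm{id}$. Decomposing both trajectories into runs, we find that
\begin{equation}\label{relation}
g_N\circ\dots\circ g_1=g'_{N'}\circ\dots\circ g'_1\circ\Theta
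\end{equation}
at the initial ray. There are countably many such equations, and both sides are real analytic. So for almost every $z$, each equation that holds at the initial ray holds as an identity of germs.

Cancel equal letters from the left of \eqref{relation} for as long as possible, and move the remaining letters $g'_j$ to the left-hand side. If the two letters that become adjacent belong to the same face, combine them. The combined letter is nontrivial, since otherwise they would have been cancelled. We obtain a reduced word equal to $\Theta$. By Lemma~\ref{lem:free} it is empty. Thus $\Theta=\mathrm{id}$, $N=N'$, and the letters $g_j$, $g'_j$ have the same face and exponents for each $j$.

Corresponding runs of $\gamma$ and $\gamma'$ therefore have the same incoming and outgoing rays, and hence the same first and last reflection points. They also contain the same number of interior chords of each type, and within a run the duration of an interior chord depends only on its type. This gives (ii) and (iii).
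\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:stadium} and~\ref{thm:spheres}]
By Proposition~\ref{prop:sep} and the ergodicity results quoted in Section~\ref{sec:main}, only the additional hypothesis of Theorem~\ref{thm:criterion} for $d=3$ remains to be checked.

Consider shear chords close to the given perpendicular segment. Both their ends are subcritical. They and the adjacent chords belong to $G$, because the two faces are dispersing. Let $c\ne c'$ be the centres of these faces. For a chord through $x$ with direction $\theta$, let $b,b'$ be the projections of $x-c$ and $x-c'$ onto $\theta^\perp$. The planes of incidence are spanned by $\theta,b$ and by $\theta,b'$. Fix $\theta$ not parallel to $c-c'$. Then $b-b'$ is a fixed nonzero vector, so the conditions $b\parallel b'$ and $b\perp b'$ confine $b$ to a line and a circle. Hence almost all nearby chords have the required properties.

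On a torus with balls removed, a shortest segment between two distinct lifted balls lies in $\Omega$ and is perpendicular to both.
\end{proof}

\section{Generic Sinai tables}\label{sec:generic}

For a generic boundary we show that split rays do not meet at all. The perturbation argument is of the kind used for ordinary billiards by Petkov and Stoyanov \cite{PS}.

Let $w$ be a finite, possibly empty, sequence of types. Start at $z$ in $\Omega_\phi$, choose the types listed in $w$ at the first $|w|$ reflections, and let $x_w(z,\phi)$ be the next reflection point. This is a smooth function on the open set where all these reflections exist and are regular.

\begin{lemma}\label{lem:generic}
For a residual set of $\phi$ and almost every $z$, the points $x_w(z,\phi)$ are pairwise distinct.
\end{lemma}

\begin{proof}
If there is a coincidence, choose a pair $w\neq w'$ with $x_w=x_{w'}$ for which the set of all prefixes of $w$ and $w'$ is as small as possible. Then $x_w=x_{w'}$ is the only coincidence among the points indexed by these prefixes. Assume $|w|\ge|w'|$, and let $\bar w$ be $w$ without its last entry.

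If $w'=\bar w$, a chord is parallel to a lattice vector. For every $\phi$ this happens only for a null set of $z$. In the remaining cases we exhibit a variation of $\phi$ under which $x_w-x_{w'}$ has nonzero derivative.

Suppose that $w$ and $w'$ differ only in their last entries. The two chords arriving at $x_w$ are not parallel, since they left $x_{\bar w}$ with the same $\eta\ne0$ and different types. A normal displacement of the boundary near $x_w$ moves $x_w$ and $x_{w'}$ along these chords, and hence with different velocities.

Otherwise $\bar w$ is not a prefix of $w'$. Rotate the normal $\nu$ at $x_{\bar w}$ by a variation that fixes this point and is supported close to it. This does not affect $x_{w'}$. The outgoing momentum at $x_{\bar w}$ is $\xi+\beta\nu$, where $\xi$ is the incoming momentum and $\beta>0$. Its variation $\dot\beta\nu+\beta\dot\nu$ is nonzero, while its length is fixed. So the outgoing ray turns, and $x_w$ moves with nonzero velocity.

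The set of pairs $(z,\phi)$ with a coincidence of one of these two kinds is therefore covered by countably many sets $\{g=0\}\cap(B\times\mathcal U)$. Here $B$ is a closed ball, $\mathcal U$ is open and convex, and $g$ is a component of some $x_w-x_{w'}$ with nonvanishing derivative in a fixed direction $\dot\phi$. The function
\[
\phi\longmapsto|\{z\in B:g(z,\phi)=0\}|
\]
is upper semicontinuous on $\mathcal U$. By Fubini's theorem on lines parallel to $\dot\phi$, it vanishes on a dense set. The set where it is positive is thus meagre, and so is the union of these countably many sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\phi$ and $z$ be as in Lemma~\ref{lem:generic}. Two trajectories from $z$ with $\gamma(t)=\gamma'(t)$ either have no reflections or have the same last reflection point. In both cases they are identical. Hence the set of all chords is separating. For small $\phi$ the domain $\Omega_\phi$ is a Sinai table, so its billiard is ergodic and Theorem~\ref{thm:criterion} applies.
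\end{proof}

\end{document}
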